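\documentclass[12pt]{amsart}
\usepackage{a4wide, amssymb}

\newcommand{\iii}{{\mathrm i}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\bs}{\backslash}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\pl}{\operatorname{pl}}
\DeclareMathOperator*{\av}{av}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

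\begin{document}

\title[Limit multiplicities and the modular group]{Limit multiplicities fail for almost all subgroups of the modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the limit multiplicity problem for subgroups of $\PSL_2(\Z)$ without the congruence condition.
We show that almost every subgroup of index $n$ has only $o(n)$ Maass cusp forms with eigenvalue below a given bound, although the corresponding surfaces converge locally to the hyperbolic plane.
The entire spherical Plancherel measure is accounted for by the winding number of the intertwining operator.
This is an unconditional form, in the index aspect, of the prediction of Phillips and Sarnak that cusp forms are scarce on typical surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $\Gamma=\PSL_2(\Z)$, let $\Gamma'$ be a subgroup of index $n$, and let $m$ be the number of cusps of $X=\Gamma'\bs\bH$.
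The continuous spectrum of the Laplacian $\Delta\ge0$ of $X$ is described by $m$ Eisenstein series. Their intertwining operator is the scattering matrix $C_X(s)$, and we write $c_X(s)$ for its determinant.
Above $1/4$ the discrete spectrum consists of cusp forms. For an interval $J$ let $N_X(J)$ be the number of cuspidal eigenvalues in $J$, counted with multiplicity, and let
\[
\mu_{\pl}(J)=\frac1{2\pi}\int_{t>0,\ \frac14+t^2\in J}t\tanh(\pi t)\,dt
\]
be the Plancherel measure of $J$.

\begin{definition}
\begin{enumerate}
\item A sequence of subgroups has the \emph{spherical limit multiplicity property} if $N_X(J)/\vol(X)\to\mu_{\pl}(J)$ for every compact interval $J\subset(1/4,\infty)$.
\item A statement holds for \emph{almost all} subgroups if the proportion of the subgroups of index $n$ for which it holds tends to one as $n\to\infty$.
\end{enumerate}
\end{definition}

The first condition is a part of the limit multiplicity property of DeGeorge and Wallach \cite{DW}.
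For uniformly discrete sequences of lattices, that property follows from Benjamini--Schramm convergence \cite{ABB}.
For non-uniform lattices one has to show in addition that the intertwining operators wind slowly.
For congruence subgroups of reductive groups, Finis, Lapid and M\"uller \cite{FLM,FL18} reduced this to a global property (TWN) and a local property (BD).
Finis and Lapid \cite{FL19} obtained limit multiplicities in this way for a large class of groups, and (BD) is now known in general \cite{GLMS}.
Both properties are expressed in terms of the factorization of the intertwining operator into local operators, and so they say nothing about non-congruence subgroups.

It is natural to ask whether the congruence condition is only a limitation of the method. The work of Phillips and Sarnak \cite{PS85,PS91} suggests that it is not, and that a surface without special structure has few cusp forms.
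Their approach, like the later ones of Wolpert \cite{Wo}, Luo \cite{Lu} and Hillairet--Judge \cite{HJ}, rests on deforming a surface or a character continuously.
It does not apply to a typical member of the finite set of subgroups of index $n$.

Our main result (Theorem \ref{TheoremMain} below) is that for every $\Lambda$ and $\epsilon>0$,
\[
N_X([0,\Lambda])\le\epsilon n\quad\text{for almost all subgroups of }\Gamma.
\]
The same is true for almost all torsion-free subgroups, that is, for the cusped random surfaces of Brooks and Makover \cite{BM}.
In both cases the surfaces converge to $\bH$ in the sense of Benjamini--Schramm.
Thus the two parts of the spectrum exchange the roles that they have for congruence subgroups: the cusp forms are negligible, and it is the winding number of $c_X$ that is governed by the Plancherel measure (Corollary \ref{CorLM}).

In place of deformations we use flips of the ideal triangulation of $X$ (cf.\ \cite{Pe}). They preserve the uniform measure on coverings and change the cusp widths only by bounded amounts.
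Green's formula gives an exact linear relation between a cusp form on $X$ and an Eisenstein series with the same eigenvalue on a flipped surface.
Since $m\to\infty$, there is a family of Eisenstein series which is almost constant on intervals much longer than $1/n$.
A single Eisenstein series must then satisfy the relation with all cusp forms in such an interval. If these are numerous, this forces it to come from the modular surface, which we can rule out.

The main analytic input is that the resolvent of $X$ is close to that of $\bH$ at any distance much larger than $1/n$ from the spectrum (Theorem \ref{TheoremLocal}).
Local laws of this kind are known for random regular graphs \cite{BHY,HY} (see also \cite{HHW}), and we borrow from that subject the use of local resampling and of continuity in the spectral parameter.
For random covers of closed surfaces there are results at scales $n^{-c}$ \cite{KT}.
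The switchings used for graphs would rearrange whole cusps of $X$, and our proof of Theorem \ref{TheoremLocal} is different.
It uses a rigidity statement (Proposition \ref{PropStationary}) related to results of Cowling--Steger \cite{CS}, Aizenman--Sims--Warzel \cite{ASW} and Backhausz--Szegedy \cite{BS}.
The slowly varying family is an analytic counterpart of a vector of least degree in a minimal polynomial basis \cite{Fo}, and Proposition \ref{PropSpread} is in the spirit of \cite{GMM}.

\section{Notation}
We fix a compact interval $J\subset(1/4,\infty)$. All spectral parameters lie in a fixed bounded set, on which implied constants may depend. The letters $c$ and $C$ denote positive constants.
We write $\sprod{u}{u'}=\int uu'$ for the bilinear pairing, $\av$ for the average over a finite set, $B_r(q)$ for a ball in $\bH$, and $\cF$ for the standard fundamental domain of $\Gamma$.
A \emph{solution} with parameter $z$ is a function $u$ with $(\Delta-z)u=0$.
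For two such functions the form $\omega(u,u')=(u\,\partial_\nu u'-u'\,\partial_\nu u)\,ds$ is closed.

\subsection*{Coverings}
The Farey tessellation divides $\bH$ into ideal triangles. We draw its dual tree through the centers $c_T$ of the triangles and the midpoints $m_e$ of the sides.
A \emph{frame} is a triangle with a marked side. After fixing a base frame, we identify $\Gamma$ with the set of frames.
Let $L,R\in\Gamma$ be the two frames obtained by crossing the marked side and marking one of the other sides of the new triangle. Let $W_d$ be the set of the $2^d$ words of length $d$ in $L$ and $R$.

A right action of $\Gamma$ on $\{1,\dots,n\}$ defines an orbifold covering $X$ of $\Gamma\bs\bH$, together with maps $\pi_v:\bH\to X$, $1\le v\le n$, such that $\pi_{v\gamma}=\pi_v\circ\gamma$.
We call the points $v$ the frames of $X$, and the images of the triangles its \emph{cells}. The cells are the vertices of the dual graph of $X$.
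For a function $\psi$ on $X$ set $\Av\psi=\av_v\psi\circ\pi_v$. This is a $\Gamma$-invariant function, which we regard again as a function on $X$. The operator $\Av$ is a contraction of $L^1(X)$.

Let $\Omega_n$ be the set of all pairs $(X,v)$ with the uniform measure.
Almost all actions are transitive \cite{Ne}, and each subgroup of index $n$ is the stabilizer of $1$ in exactly $(n-1)!$ transitive actions. We may therefore work with $\Omega_n$ instead of subgroups.
In the torsion-free case we take $6\mid n$ and keep only the $X$ without elliptic points. These are also almost all connected \cite{BM}. All arguments apply to both cases.

On the $\Gamma$-translates of the horoball $\{\Im>1\}$ we use the standard coordinates $x+\iii y$, and we set $y=1$ elsewhere. We call $y$ the \emph{height}.
For $q\in X$ let $\iota(q)=\max(1,y/b)$ if $q$ lies in a cusp of width $b$, and $\iota(q)=1$ otherwise. On $\bH$ we set $\iota=1$.
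On a ball of bounded radius around a lift of $q$, the covering map is $O(\iota(q))$-to-one. Set
\[
X^0=\{\iota\le4\},\qquad \abs{u}_q=\iota(q)^{-1/2}\norm{u}_{C^3(B_1(q))},
\]
where $u$ is lifted to $\bH$.
If $\iota(q)>1$, the closed horocycle through $q$ has length $1/\iota(q)$. Hence the non-constant part of $u$, and the derivatives $(y\partial_x)^ju$ for $j=1,2$, are $O(\iota(q)^{-1/2}\abs u_q)$ at $q$.

\subsection*{Standard estimates}
Fix a real radial bump function $\kappa$ of small support whose spherical transform $\hat\kappa(z)$ does not vanish for the parameters under consideration. Let $\kappa_p$ be its translate centered at $p$.
A solution satisfies $u(p)=\hat\kappa(z)^{-1}\sprod u{\kappa_p}$. Expanding $\kappa_p$ in a real orthonormal basis $(f_k)$ of Dirichlet eigenfunctions of $B_3(q)$, we get for solutions on $B_3(q)$
\begin{equation}\label{EqInterior}
\norm u_{C^3(B_2(q))}\ll_A\sum_kk^{-A}\abs{\sprod u{f_k}}.
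\end{equation}
The push-forward of $f_k$ to $X$ has $L^2$-norm $O(k^C\iota(q)^{1/2})$.
Let $(u_j)$ be a real orthonormal basis of cusp forms with eigenvalues $\lambda_j$, and let $E_1,\dots,E_m$ be the Eisenstein series, normalized as in \cite{Iw}. Bessel's inequality gives, uniformly in $X$ and $q$,
\begin{equation}\label{EqBessel}
\sum_{\lambda_j\le\Lambda}\abs{u_j}_q^2+\int_{t^2\le\Lambda}\sum_i\abs{E_i(\tfrac12+\iii t)}_q^2\,dt\ll_\Lambda1 .
\end{equation}
In particular, $\sum_{\lambda_j\le\Lambda}u_j(q)^2\ll1$.
The Maass--Selberg relations \cite[Ch.~6]{Iw} show that for $t$ in a compact subset of $(0,\infty)$
\begin{equation}\label{EqMS}
\sum_i\norm{E_i^\circ(\tfrac12+\iii t)}_2^2=-\frac{c_X'}{c_X}(\tfrac12+\iii t)+O(m),
\end{equation}
where $E_i^\circ$ is $E_i$ with its constant terms removed outside $X^0$. By \eqref{EqBessel}, the integral of $\abs{c_X'/c_X}$ over such a set is $O(n)$.

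If $F$ is the Cauchy transform of a finite complex measure $\nu$ on $\R$, its vertical maximal function is of weak type $L^1$ (Kolmogorov's inequality). Consequently
\begin{equation}\label{EqKolmogorov}
\int_J\sup_{\eta>0}\abs{F(\lambda+\iii\eta)}^{1/2}\,d\lambda\ll\norm\nu^{1/2}.
\end{equation}

\subsection*{The hyperbolic plane}
Write $G_X(z)=(\Delta-z)^{-1}$. For $z=s(1-s)$ with $\Re s>1/2$, the kernel of $G_\bH(z)$ is a multiple of
\begin{equation}\label{EqFree}
\xi^s\,{}_2F_1(s,s;2s;\xi),\qquad \xi=4\Im p\,\Im q/\abs{p-\bar q}^2 .
\end{equation}
For $\lambda\in J$ let $G^\pm=G_\bH(\lambda\pm\iii0)$, let $s_\pm$ be the corresponding values of $s$, and let $\Phi=(G^+-G^-)/2\iii$. The kernel $\Phi$ is a positive multiple of the spherical function.
Let $P_\theta$, $\theta\in\partial\bH$, be the Poisson kernel, and set $\hat\varphi_\pm(\theta)=\sprod\varphi{P_\theta^{s_\pm}}$.
We normalize the rotation invariant measure $d\theta$ by $\sprod{\bar\varphi}{\Phi\varphi}=\int\abs{\hat\varphi_\pm}^2d\theta$.

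\begin{lemma}\label{LemmaRellich}
Let $Z\subset\bH$ be a closed set with finitely many limit points on $\partial\bH$. Let $\tau=\sum\tau_k$, where the $\tau_k$ are distributions with compact support in $Z$ whose norms as functionals on $C_b^3(\bH)$ are summable.
If $\Phi\tau=0$, then $G^+\tau$ vanishes on every component of $\bH-Z$ which abuts on an arc of $\partial\bH$.
\end{lemma}

\begin{proof}
Near a point of $\R\subset\partial\bH$ outside the closure of $Z$, formula \eqref{EqFree} gives $G^\pm\tau(p)=(\Im p)^{s_\pm}a_\pm(p)$, with $a_\pm$ real analytic across the boundary.
By assumption the two functions are equal. Since $s_+-s_-$ is non-zero and purely imaginary, $a_\pm=0$. Now use analytic continuation.
\end{proof}

\subsection*{Surgeries}
Let $P\subset\bH$ be an ideal polygon consisting of finitely many Farey triangles. Its complement is the union of half-planes $H_e$, indexed by the sides $e$ of $P$.
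Choose another combinatorial triangulation of $P$, and let $P'$ be the polygon obtained by gluing ideal triangles accordingly, midpoint to midpoint.
Attaching the $H_e$ to $P'$, we obtain a new copy of the tessellated plane. A \emph{surgery} $g$ consists of these data and a base frame in the new plane.
Let $\gamma_e$ be the isometry from the new plane to the old one which is the identity on $H_e$.
If $e$ and $e'$ meet at a vertex, then $\gamma_e^{-1}\gamma_{e'}$ is a horizontal translation at this vertex. Its size is the change in the number of triangles of the polygon at the vertex.

Every surgery is a composition of changes of frame and \emph{flips}, in which the diagonal of a quadrilateral is replaced by the other diagonal.
Write $\Gamma=\langle a\rangle*\langle b\rangle$, where $a$ crosses the marked side and $b$ rotates the triangle.
Define the flip on $\Omega_n$ as follows. If $v$ and $va$ lie in distinct $3$-cycles $(v,v_1,v_2)$ and $(va,v_3,v_4)$ of $b$, replace these by $(v,v_2,v_3)$ and $(va,v_4,v_1)$. Otherwise do nothing. This is a bijection.
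Fixing a decomposition of each surgery $g$, we obtain a \emph{measure preserving} map $(X,v)\mapsto g(X,v)=(X',v')$.
If $\pi_v$ is injective on a sufficiently large union of triangles, then $X'$ arises from $X$ by replacing $P$ by $P'$.

For functions $u$ on $X$ and $u'$ on $X'$, or on the old and the new plane, set
\[
\cW(u,u')=\lim_{Y\to\infty}\sum_e\int_{e\cap\{y\le Y\}}\omega(u,u').
\]
Let $q_{e,j}$, $j\in\Z$, be the point of $e$ at signed distance $j$ from $m_e$. Then
\begin{equation}\label{EqW}
\abs{\cW(u,u')}\ll_g\sum_e\sum_{j\in\Z}e^{-\abs j}\abs u_{q_{e,j}}\abs{u'}_{q_{e,j}},
\end{equation}
and the part of the integral above height $Y$ is bounded by the terms with $\abs j\ge\log Y-1$.
Indeed, the two sides at a vertex have opposite normals and bounded horizontal distance. Their combined integrand is therefore $O(\abs{u_xu'_x}+\abs{uu'_{xx}}+\abs{u_{xx}u'})\,dy$, with each factor maximized between the two sides. This is $O(y^{-2}\abs u_q\abs{u'}_q)\,dy$.

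\subsection*{Random coverings}
Let $\ell_n\to\infty$ sufficiently slowly. Call a frame \emph{regular} if the ball of radius $\ell_n$ around it in the dual graph is a trivalent tree without elliptic points.

\begin{lemma}\label{LemmaRandom}
The following hold for almost all $X$.
\begin{enumerate}
\item All but $o(n)$ frames are regular. Moreover, $m=o(n)$, and $m$ exceeds any given bound.
\item For fixed $d$ and all Hilbert space valued functions $\alpha,\beta$ supported on regular frames,
\[
\av_{v,\ \gamma\in W_d}(\alpha_v,\beta_{v\gamma})=(\av\alpha,\av\beta)+O\bigl(e^{-cd}(\av\norm{\alpha_v}^2)^{1/2}(\av\norm{\beta_v}^2)^{1/2}\bigr),
\]
with absolute constants.
\item For fixed $\epsilon>0$ there is $\delta=\delta(\epsilon)>0$ with the following property. From any subgraph of the dual graph with at most $\delta n$ vertices and with non-negative edge weights, one can delete edges carrying at most $\epsilon$ times the total weight, so that the orbifold fundamental group of each remaining component is finite or virtually infinite cyclic.
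\end{enumerate}
\end{lemma}

\begin{proof}
The expected numbers of fixed points of $a$ and $b$ are $O(n^{1/2})$ and $O(n^{1/3})$ \cite{MW}. Given these numbers, $a$ induces a uniformly random partial matching of the points in the $3$-cycles of $b$.
Complete it at random, adding a vertex if parity requires it. Up to an event of probability $o(1)$, the result is a cubic graph $\mathcal G$ of the configuration model, which differs from the dual graph in $o(n)$ edges.

The numbers of cycles of lengths $k=1,2,\dots$ are asymptotically independent Poisson variables with means $2^k/2k$ \cite{Bol}, and such a cycle surrounds a cusp with probability $2^{1-k}$. This gives (1), since $\sum1/k$ diverges and the cusps at a regular frame have width at least $\ell_n$.
Assertion (2) follows from the spectral gap of the non-backtracking walk on $\mathcal G$, that is, from Friedman's theorem \cite{Bor}.

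For (3) let $\ell>2/\epsilon$. Among the first $\ell$ layers of edges around the set of cells with elliptic points, delete the lightest.
By a first moment count, a ball of radius $10\ell$ which contains an elliptic point contains no cycle, and it contains either one elliptic point or two of order $2$. So the components inside the deleted layer are as required.
The rest is a subgraph of $\mathcal G$, in which any $k\le\delta n$ vertices span at most $(1+\epsilon/2)k$ edges, by the usual first moment bound (cf.\ \cite[\S4.6]{HLW}).
Go through its edges by decreasing weight, and delete those which would create a component with two independent cycles.
This is the greedy algorithm in the bicircular matroid. Hence the number of deleted edges in an initial segment $A$ is the sum of $(\#\text{edges}-\#\text{vertices})^+$ over the components of $A$, which is at most $\epsilon\abs A/2$. Now sum by parts.
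\end{proof}

By (1) and finite propagation speed, the spectral measure of a fixed test function, transplanted to a random frame, converges to its spectral measure on $\bH$.
By (2), any weak limit of the empirical distributions $\av_v\delta_{\psi\circ\pi_v}$ of functions $\psi$ on $X$ is ergodic under $\Gamma$. Indeed, (2) passes to the limit for bounded continuous observables, and then extends to square integrable ones.

\section{The main result}

\begin{theorem}\label{TheoremMain}
Let $\Lambda,\epsilon>0$. Then $N_X([0,\Lambda])\le\epsilon n$ for almost all subgroups of index $n$ of $\PSL_2(\Z)$, and also for almost all torsion-free subgroups of index $n$, $6\mid n$.
\end{theorem}

We deduce this from four statements, which are proved in the next three sections.
From now on $\lambda$ is uniformly distributed in $J$ and independent of $(X,v)\in\Omega_n$. Kernels on $X$ are lifted to $\bH\times\bH$ by $\pi_v$.

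\begin{theorem}\label{TheoremLocal}
Suppose that $\eta_n\to0$ and $n\eta_n\to\infty$. Then $G_X(\lambda+\iii\eta_n)-G_\bH(\lambda+\iii\eta_n)$ tends to zero in probability, with all derivatives, on compact subsets of $\bH\times\bH$.
\end{theorem}

\begin{proposition}\label{PropStationary}
Fix $\lambda\in J$. Let $\mu=(\mu_{\varphi,\varphi'})$ be a random family of measures on $\partial\bH$, sesquilinear in $\varphi,\varphi'\in C_c^\infty(\bH)$, with $\mu_{\varphi,\varphi}\ge0$.
Assume that $\mu_{\varphi,\varphi'}(\partial\bH)=\sprod{\bar\varphi}{\rho\varphi'}$, where the smooth kernel $\rho$ is a solution with parameter $\lambda$ in each variable.
If the law of $\mu$ is $\Gamma$-invariant and $\E\int_\cF\rho(p,p)\,dp<\infty$, then there are random numbers $\alpha_\pm\ge0$ such that almost surely
\[
\mu_{\varphi,\varphi'}=\bigl(\alpha_+\overline{\hat\varphi_+}\hat\varphi'_++\alpha_-\overline{\hat\varphi_-}\hat\varphi'_-\bigr)\,d\theta .
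\]
In particular, $\rho=(\alpha_++\alpha_-)\Phi$.
\end{proposition}

\begin{proposition}\label{PropSpread}
Let $\psi\in L^1(X)$ be a solution with parameter $s(1-s)$, where $\abs{\Re s-1/2}\le1/10$ and $s$ is bounded away from $\R$.
\begin{enumerate}
\item In each cusp, $\int_{y\ge Yy_0}\abs\psi\ll Y^{-1/3}\int_{y_0\le y\le4y_0}\abs\psi$ for all $y_0,Y\ge1$.
\item There are constants $Y,\delta>0$ such that for almost all $X$ and all such $\psi$, at least $\delta n$ cells contain a point of height at most $2Y$ where $\abs\psi+\abs{\nabla\psi}\ge\delta\norm\psi_1/n$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{PropFamily}
Let $J$ be sufficiently short and let $X$ be connected with $m\ge2$. There is a holomorphic family $\psi(z)\in L^1(X)$ of solutions with parameter $z$, defined on a fixed complex neighborhood of $J$ and not identically zero, such that $\Av\psi(z)=0$ and the following holds.
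For small $r>0$, we have
\begin{equation}\label{EqSlow}
\sup_{\abs{z-\lambda}\le r}\norm{\psi(z)}_1\le3\norm{\psi(\lambda)}_1
\end{equation}
for all $\lambda\in J$ outside a set of measure $O(r(n/m+\log n))$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{TheoremMain}]
For any interval $I$ we have
\begin{equation}\label{EqCount}
\frac{N_X(I)}n=\av_v\int_\cF\sum_{\lambda_j\in I}u_j(\pi_vp)^2\,dp,
\end{equation}
and the integrand is bounded by \eqref{EqBessel}. By the convergence of spectral measures, the interval $[0,1/4+\epsilon]$ contributes $O(\epsilon)+o(1)$. So it suffices to show that $\E N_X(J)=o(n)$ for short intervals $J$.

By Lemma \ref{LemmaRandom}, we can choose $r=r_n$ and $\eta=\eta_n$ such that $n\eta\to\infty$, $\eta/r\to0$, and $r(n/m+\log n)\to0$ in probability.
Let $(X',v')$ be the flip of $(X,v)$, and let $\psi(z)$ be the family given by Proposition \ref{PropFamily} for $X'$.
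Discarding an event of probability $o(1)$, we may assume that $v$ is regular and that \eqref{EqSlow} holds, and normalize by $\norm{\psi(\lambda)}_1=n$. Set
\[
\rho_n(p,q)=\eta^{-1}\sum_{\abs{\lambda_j-\lambda}\le\eta}u_j(\pi_vp)\,u_j(\pi_vq),\qquad\psi_n=\psi(\lambda)\circ\pi_{v'}.
\]
These are tight in $C^\infty$, by \eqref{EqBessel} and interior estimates. Let $(\lambda,\rho,\psi)$ be any subsequential limit in law of $(\lambda,\rho_n,\psi_n)$. We show in four steps that $\rho=0$.

\emph{The kernel $\rho$ is a multiple of $\Phi$.}
As Hermitian forms, $0\le\rho_n\le2\Im G_X(\lambda+\iii\eta)$. Hence $0\le\rho\le2\Phi$ by Theorem \ref{TheoremLocal}.
The functions $\hat\varphi_+$ are dense in $L^2(\partial\bH)$, so that $\sprod{\bar\varphi}{\rho\varphi}=\norm{A\hat\varphi_+}^2$ for a unique bounded operator $A\ge0$.
The map $\varphi\mapsto\hat\varphi_+$ intertwines translations with the unitary principal series. Therefore Proposition \ref{PropStationary} applies, conditionally on $\lambda$, to $\mu_{\varphi,\varphi}=\abs{A\hat\varphi_+}^2d\theta$. It gives $\rho=\alpha\Phi$ with a random $\alpha\ge0$.

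\emph{The functional $\tau=\cW(\cdot,\psi)$ satisfies $\alpha\,\Phi\tau=0$.}
Cusp forms decay exponentially, so Green's formula on $X-P=X'-P'$ gives
\begin{equation}\label{EqOrthogonal}
\cW(u_j,\psi(\lambda_j))=0.
\end{equation}
Let $q=q_{e,k}$ and set $V_q^2=\eta^{-1}\sum_{\abs{\lambda_j-\lambda}\le\eta}\abs{u_j}_q^2$. Then $\E V_q^2\ll1$ by \eqref{EqBessel}.
As $v'$ varies, the balls $B_2(q)$ cover each point of $X'$ at most $O(e^{\abs k})$ times, and they lie at height $\asymp e^{\abs k}$.
By Proposition \ref{PropSpread}(1) and \eqref{EqSlow}, we get $\av_{v'}\abs{\psi(z)}_q\ll e^{2\abs k/3}$ for $\abs{z-\lambda}\le r$. Cauchy's formula then gives
\[
\E\sup_{\abs{z-\lambda}\le\eta}\abs{\psi(z)-\psi(\lambda)}_q\ll\frac\eta r\,e^{2\abs k/3}.
\]
Let $\tau_{n,Y}$ be the functional $\cW(\cdot,\psi_n)$ truncated at height $Y$.
Combining these bounds with \eqref{EqOrthogonal}, \eqref{EqW} and the inequalities of Minkowski and Cauchy--Schwarz, we obtain
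\[
\E\sprod{\overline{\tau_{n,Y}}}{\rho_n\tau_{n,Y}}^{1/4}\ll(\eta/r)^{1/2}+Y^{-1/6}.
\]
Let $n\to\infty$ and then $Y\to\infty$. Almost surely $\sum e^{-\abs k}\abs\psi_{q_{e,k}}<\infty$, so that $\tau$ is a distribution as in Lemma \ref{LemmaRellich}, with $Z=\partial P$. We find that $\alpha\sprod{\bar\tau}{\Phi\tau}=0$, which gives the claim because $\Phi\ge0$.

\emph{If $\alpha>0$, then $\psi$ is $\Gamma$-invariant.}
By Lemma \ref{LemmaRellich}, the layer potential $G^+\tau$ vanishes outside $P$.
By the jump relations, its Cauchy data on the inner side of $e$ are those of $\psi\circ\gamma_e^{-1}$, up to a sign independent of $e$.
By unique continuation, the four functions $\psi\circ\gamma_e^{-1}$ coincide.
A flip changes the number of triangles at each vertex by one. Hence $\psi$ is invariant under the full stabilizers of the vertices of $P'$, and these generate $\Gamma$.

\emph{Almost surely, $\psi$ is not $\Gamma$-invariant.}
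Along a further subsequence, the pair consisting of $\lambda$ and the empirical distribution of $\psi_n$ over the frames $v'$ converges in law. By Skorokhod's theorem we may consider an individual convergent sequence, with parameters $\lambda^{(n)}\to\lambda$.
The limit distribution is ergodic. So if it charges the $\Gamma$-invariant functions, it is the point mass at a single solution $f\in L^1(\Gamma\bs\bH)$.
Almost surely $\lambda$ is not a cuspidal eigenvalue of $\Gamma$, and then $f=\beta E^\Gamma(\lambda)$, where $E^\Gamma$ is the Eisenstein series of $\Gamma$.
The solutions $\psi(\lambda^{(n)})-\beta E^\Gamma(\lambda^{(n)})$ on $X'$ then tend to zero in $C^1$, up to any fixed height, on all but $o(n)$ cells.
By Proposition \ref{PropSpread}(2), their $L^1$-norms are $o(n)$. Applying $1-\Av$ gives $\norm{\psi(\lambda^{(n)})}_1=o(n)$, contrary to the normalization.

We conclude that $\rho_n\to0$ in probability.
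For fixed $p$, the non-negative variables $\Im\sprod{\kappa_p}{G_X(\lambda+\iii\eta)\kappa_p}$, restricted to regular frames, converge in probability by Theorem \ref{TheoremLocal}. Their means converge to the mean of the limit, by the convergence of spectral measures.
So they are uniformly integrable, and hence so are the variables $\sprod{\kappa_p}{\rho_n\kappa_p}$.
Integrating over $\lambda$, we get $\E\sum_{\lambda_j\in J}u_j(\pi_vp)^2\to0$. Now apply bounded convergence in \eqref{EqCount}.
\end{proof}

\section{Stationary solutions}

\begin{proof}[Proof of Proposition \ref{PropStationary}]
Translating by an independent uniform element of a fundamental domain for $\Gamma$ in $\PSL_2(\R)$, we may assume that the law of $\mu$ is invariant under $\PSL_2(\R)$. Then $\E\rho$ is a finite multiple of $\Phi$.
By the Cauchy--Schwarz inequality, $\mu$ extends to compactly supported distributions $\varphi,\varphi'$, and $(p,q)\mapsto\E\mu_{\delta_p,\delta_q}$ is smooth for the total variation norm.
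This map is equivariant. In particular, its values are smooth vectors for the rotation group, and so they have smooth densities $M_\theta(p,q)$.

Each $M_\theta$ is a positive semidefinite kernel and a solution in both variables. Take $\theta=\infty$ and write $M_\infty(p,q)=(\Psi(p),\Psi(q))$ for a Hilbert space valued function $\Psi$ on the upper half-plane. Then
\[
\Psi_{xx}+\Psi_{yy}+\lambda y^{-2}\Psi=0 .
\]
By equivariance, $M_\infty$ is invariant under horizontal translations and homogeneous of degree one. Thus
\[
\norm\Psi^2=a_0y,\qquad\norm{\Psi_x}^2=a_1/y,\qquad\norm{\Psi_y}^2=a_2/y .
\]
Pair the differential equation with $\Psi$ and with $\Psi_y$, take real parts, and use translation invariance to move one derivative in $x$. This gives $a_2+a_1=\lambda a_0$ and $a_2-a_1=\lambda a_0$.
Hence $\Psi_x=0$, and $\Psi$ is a combination of $y^{s_+}$ and $y^{s_-}$.
In other words, for every $\theta$ the form $M_\theta$ vanishes on the functions $\varphi$ with $\hat\varphi_+(\theta)=\hat\varphi_-(\theta)=0$.

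On a small arc, choose $\varphi_1,\varphi_2$ such that the vectors $(\hat\varphi_{i,+}(\theta),\hat\varphi_{i,-}(\theta))$ are independent. For any $\varphi$ there are continuous coefficients such that both transforms of $\varphi-b_1(\theta)\varphi_1-b_2(\theta)\varphi_2$ vanish at $\theta$.
Inserting this expression into both arguments of $\mu$, we get a positive measure on the arc with mean zero. It vanishes almost surely. Therefore
\[
\mu_{\varphi,\varphi'}=\sum_{i,j\in\{\pm\}}\overline{\hat\varphi_i}\,\hat\varphi'_j\,\nu_{ij}
\]
for a positive semidefinite matrix $(\nu_{ij})$ of random measures.

The functions $h_\pm=\int P_\theta\,d\nu_{\pm\pm}$ are non-negative and harmonic, and their laws are invariant.
The bounded superharmonic function $h_\pm/(1+h_\pm)$ has constant mean, so it is harmonic, and $h_\pm$ is constant. Thus $\nu_{\pm\pm}=\alpha_\pm d\theta$.
Finally, the function $k=(1+h_++h_-)^{-1}\int P_\theta^{2s_+}d\nu_{-+}$ is uniformly bounded and has an invariant law. It is an eigenfunction with the non-real eigenvalue $2s_+(1-2s_+)$.
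Since $\E(\bar k\Delta k)=\E\abs{\nabla k}^2$ is real, $k=0$. By the injectivity of the Poisson transform, $\nu_{-+}=0$.
\end{proof}

\section{The resolvent near the spectrum}
In this section we prove Theorem \ref{TheoremLocal}. We first show that in any limit of the resolvents, the flux through every boundary arc is non-negative. Proposition \ref{PropStationary} then leaves only two possibilities for the limit, and one of them is excluded by continuity in $\Im z$.

For the last step we have to allow $\Im z$ to depend on the surface. Let $\mathcal A_n$ be events depending only on $(X,\lambda)$, with probabilities bounded below.
Let $\eta(X,\lambda)\in[\eta_n,1]$ tend to zero in probability on $\mathcal A_n$, and set $z=\lambda+\iii\eta(X,\lambda)$. We condition on $\mathcal A_n$.
For a surgery $g$ let $G^g$ be the lifted resolvent kernel of $g(X,v)$ at this point $z$. Let $G$ be that of $(X,v)$.

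For each triangle $T$ choose, equivariantly, a $1/4$-dense subset $Q_T$ of the $3$-neighborhood of $T$ with boundedly many points in each unit ball. It has $O(1+d)$ points within distance $d$ of $c_T$.
Let $\norm G_{p,q}$ be the norm of $G$ as an operator from $L^2(B_2(q))$ to $L^2(B_2(p))$, and set
\[
[u]_T=\sum_{q\in Q_T}e^{-d(q,c_T)/2}\abs u_q,\qquad
[G]_{T,T'}=\sum_{p\in Q_T,\ q\in Q_{T'}}e^{-d(p,c_T)/2-d(q,c_{T'})/2}\norm G_{p,q}.
\]
We also need the variable
\[
M(X,\lambda)=\sup_{0<\eta\le1}\frac1n\int_{X^0}\Im\sprod{\kappa_p}{G_X(\lambda+\iii\eta)\kappa_p}\,dp,
\]
which is tight by \eqref{EqKolmogorov}.

\begin{lemma}\label{LemmaLimit}
Along a subsequence, $\lambda$, $M$ and all kernels $G^g-G_\bH(z)$ converge jointly in law, the latter in $C^\infty$ on compact sets. The limits, denoted by the same letters, have the following properties.
\begin{enumerate}
\item Each $G^g$ is symmetric, $\Im G^g\ge0$, and $G^g-G^+$ is a smooth solution in both variables. Conditionally on $(\lambda,M)$, the law of $G$ is $\Gamma$-invariant and $\int_\cF\Im G(p,p)\,dp$ has finite mean.
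\item There are numbers $A(T,T')\ll1$, independent of $g$, such that $\E[G^g]_{T,T'}^{1/2}\le A(T,T')$ and
$\av_{\gamma\in W_d}A(T,\gamma T')\ll e^{-cd}$, uniformly in $T$ and $T'$.
\item If $\varphi$ and $\varphi'$ are test functions supported in the interiors of the polygons $P$ and $P'$ of $g$, then $\cW(G\varphi,G^g\varphi')=0$ almost surely.
\end{enumerate}
\end{lemma}

\begin{proof}
We estimate suprema over all $\eta\in[\eta_n,1]$, without conditioning. Such estimates apply to every $G^g$, because $g$ preserves the measure on $\Omega_n$. Conditioning costs only a constant factor. Events of probability $o(1)$ may be discarded, by Fatou's lemma.

Let $f,f'$ be real compactly supported functions in the Sobolev space $H^1(\bH)$, of $L^2$-norm one. Let $f_v$ be the push-forward of $f$ under $\pi_v$ if $v$ is regular, and zero otherwise.
By \eqref{EqKolmogorov}, the quantity
\[
S_\gamma=\av_v\int_J\sup_{\eta\ge\eta_n}\abs{\sprod{f_v}{G_X(\lambda+\iii\eta)f'_{v\gamma}}}^{1/2}d\lambda
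\]
is $O(1)$ for large $n$. We claim that for $X$ as in Lemma \ref{LemmaRandom},
\begin{equation}\label{EqDecay}
\av_{\gamma\in W_d}S_\gamma\ll e^{-cd}+o(1),
\end{equation}
where only the term $o(1)$ depends on $f$ and $f'$.

For $\lambda\in\R$ let $a_v=\eta_n^{1/2}G_X(\lambda+\iii\eta_n)f_v\in L^2(X)$, and define $b_v$ similarly from $f'$. Then $\Im\sprod{f_v}{G_Xf'_{v\gamma}}=(a_v,b_{v\gamma})$.
Set $U^2=\av(\norm{a_v}^2+\norm{b_v}^2)$. The measures $U^2d\lambda$ have mass at most $2\pi$, and they are tight because $f,f'\in H^1$.
The supports of the $f_v$ have bounded overlap, so that $\av\abs{(a_v,h)}^2\ll_f(n\eta_n)^{-1}$ for unit vectors $h$.
Hence the average of the positive operators $\alpha_v=a_v\otimes\bar a_v/\norm{a_v}$ has operator norm $o(1)$.
Define $\beta_v$ in the same way, and apply Lemma \ref{LemmaRandom}(2) in the space of Hilbert--Schmidt operators. We get
\[
\Bigl(\av_{v,\gamma}\abs{(a_v,b_{v\gamma})}\Bigr)^2\le U^2\av_{v,\gamma}(\alpha_v,\beta_{v\gamma})\ll o(1)U^3+e^{-cd}U^4 .
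\]
Using this for bounded $\lambda$, and the trivial bound $U^4$ for large $\lambda$, we obtain
\[
\av_{v,\gamma}\int_\R\abs{\Im\sprod{f_v}{G_X(\lambda+\iii\eta_n)f'_{v\gamma}}}\,d\lambda\ll e^{-cd/2}+o(1).
\]
Above the line $\Im z=\eta_n$, the matrix coefficient is the Cauchy transform of $1/\pi$ times its imaginary part on that line. So \eqref{EqDecay} follows from \eqref{EqKolmogorov}.

On a fixed compact set, and for large $n$, the kernel $G-G_\bH(z)$ is a smooth solution in both variables. By \eqref{EqInterior} and the bound $S_1\ll1$ it is tight.
Also, $G-\hat\kappa^{-2}\kappa*G*\kappa$ is there a bounded convolution operator of small range. Therefore
\[
\norm G_{p,q}\ll\mathbf 1_{d(p,q)\le5}+\sum_{k,k'}(kk')^{-10}\abs{\sprod{f_k}{Gf'_{k'}}},
\]
with the Dirichlet bases of $B_3(p)$ and $B_3(q)$.
The elements $\gamma\in\Gamma$ with $d(p,\gamma q)\le5$ either are bounded in number or lie in one coset of the stabilizer of a cusp. In both cases only $O(1)$ of them belong to $W_d$.
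Now \eqref{EqDecay} gives (2), if we pass to a subsequence along which the countably many expectations involved converge.
Assertion (1) follows from Fatou's lemma and the fact that $z$, $M$ and $\mathcal A_n$ do not depend on $v$.

For finite $n$, the identity in (3) is Green's formula on $X-P$ for two square integrable solutions.
For $q$ of large height, \eqref{EqInterior} and \eqref{EqKolmogorov} give $\E\abs{G\varphi}_q^{1/2}\ll1$ uniformly in $q$ and $n$, and likewise for $G^g\varphi'$.
By \eqref{EqW}, the part of $\cW$ above height $Y$ has moment of order $1/4$ bounded by $O(Y^{-1/4})$. So the identity passes to the limit.
\end{proof}

We now work with such a limit. By Lemma \ref{LemmaLimit}(2) and the Borel--Cantelli lemma, a random infinite word in $L$ and $R$ almost surely defines a ray $T_0,T_1,\dots$ in the dual tree with
\begin{equation}\label{EqRay}
d(c_{T_0},c_{T_j})\gg j,\qquad\E[G]_{T,T_j}^{1/2}\ll_Te^{-cj}\quad\text{for all }T.
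\end{equation}
Fix one such ray, and let $\Theta\subset\partial\bH$ be the $\Gamma$-orbit of its endpoint. It is a dense set of irrational points. By invariance, every ray ending in $\Theta$ satisfies \eqref{EqRay} for large $j$.
For $u=G\varphi$, interior estimates give $\E[u]_T^{1/2}\ll_\varphi1$ for all $T$, and $\E[u]_{T_j}^{1/2}\ll e^{-cj}$ along each such ray.

Let $I$ be an arc with endpoints in $\Theta$. Let $u,u'$ be solutions outside a compact set which decay exponentially along these rays.
Define $B_I(u,u')$ as the integral of $\omega(u,u')$ over a curve which separates $I$ from that compact set and eventually follows the rays to the endpoints of $I$. The normal points towards $I$.
This is additive in $I$, and the total flux of $u=G\varphi$ is
\[
B_{\partial\bH}(\bar u,u)=2\iii\sprod{\bar\varphi}{(\Im G)\varphi}.
\]
From the asymptotics of \eqref{EqFree} we have
\begin{equation}\label{EqFreeFlux}
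B_I(G^\pm\varphi,G^\pm\varphi')=0,\qquad B_I(\overline{G^\pm\varphi},G^\pm\varphi')=\pm2\iii\int_I\overline{\hat\varphi_\pm}\hat\varphi'_\pm\,d\theta .
\end{equation}
The next lemma is the central step.

\begin{lemma}\label{LemmaFlux}
Let $u=G\varphi$ and $u'=G\varphi'$. Almost surely, $B_I(u,u')=0$ and $B_I(\bar u,u)/2\iii\ge0$.
\end{lemma}

\begin{proof}
The idea is to pull the two sides of the line joining the endpoints of $I$ far apart by a surgery.

\emph{The surgery.}
Let $(T_j)_{j\in\Z}$ be the line in the dual tree between the endpoints of $I$. Fix a polygon which contains $T_0$ and has the supports of $\varphi$ and $\varphi'$ in its interior.
For large $\ell$ let $P$ be its union with the $T_j$, $\abs j\le2\ell$. It has $O(\ell)$ sides. For a side $e$ let $T(e)$ be the adjacent triangle of $P$.
The sides belonging to the $T_j$ with $j>\ell$ form a run of $\ell+1$ consecutive sides, and so do those with $j<-\ell$. We call these the \emph{neck sides}.
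The remaining sides are called \emph{left} if they face $I$, and \emph{right} otherwise.

In the new triangulation, we separate the left sides and the right sides from the rest by two diagonals, and triangulate these two parts in some fixed way.
The neck between the two diagonals is triangulated by a path of $2\ell+2$ triangles, each containing one neck side.
Such paths correspond to the words $\gamma\in W_{2\ell+2}$ with equally many letters $L$ and $R$, which form a proportion $\gg\ell^{-1/2}$ of all words.
Place the base frame at the left diagonal, pointing into the neck. Then the triangles of the left part do not depend on $\gamma$, and those of the right part are the translates by $\gamma$ of fixed triangles.
Let $T'(e)$ be the triangle of $P'$ adjacent to $e$, and let $G'=G^g$. By Lemma \ref{LemmaLimit}(2) we can choose $\gamma$ so that
\begin{equation}\label{EqFar}
\E[G']_{T'(e),T'(e')}^{1/2}\ll e^{-c\ell}\quad\text{for all left sides $e$ and right sides $e'$.}
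\end{equation}
On the other hand, by \eqref{EqRay},
\begin{equation}\label{EqNeck}
\E[u]_{T(e)}^{1/2}+\E[u']_{T(e)}^{1/2}\ll e^{-c\ell}\quad\text{for all neck sides $e$.}
\end{equation}

\emph{Transplanting $u$.}
On the new plane take cutoffs $\tilde\chi_e\ge0$ which equal $1$ within distance $1/2$ of $H_e$ and vanish beyond distance $1$.
Set $\chi_e=\tilde\chi_e\,h(\sum_{e'}\tilde\chi_{e'})$, where $h$ is smooth and $h(t)=1/t$ for $t\ge1$. Define
\[
\tilde u=\sum_e\chi_e\cdot(u\circ\gamma_e),\qquad\sigma=(\Delta-\lambda)\tilde u,
\]
and similarly $\tilde u'$ and $\sigma'$. Then $\tilde u=u$ on $H_e$ beyond distance $1$ from $e$, and $\sigma$ is supported within distance $1$ of the sides.
Above height $C\ell$ at a vertex of $P'$, only the two adjacent sides $e,e'$ contribute, and $\chi_e+\chi_{e'}=1$. There $u\circ\gamma_e$ and $u\circ\gamma_{e'}$ differ by a translation of hyperbolic size $O(\ell/y)$, so that $\sigma$ is $O(\ell/y)$ times the local norm of $u$.
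Elsewhere the derivatives of the $\chi_e$ are $O(\ell^C)$.
We can therefore write $\sigma=\sum\sigma_e$, where $\sigma_e$ is supported within distance $1$ of $e$ and
\[
\abs{\sigma_e(q)}\ll\ell^Ce^{-d(q,m_e)/2}[u]_{T(e)} .
\]
It follows that for any measurable sets $D,D'$,
\begin{equation}\label{EqBilinear}
\abs{\sprod{\mathbf 1_D\sigma_e}{G'(\mathbf 1_{D'}\sigma'_{e'})}}\ll\ell^C[u]_{T(e)}[u']_{T(e')}[G']_{T'(e),T'(e')} .
\end{equation}

We claim that $\tilde u=G'\sigma$. Let $Z_Y$ be the $2$-neighborhood of $P'$, cut off at height $Y$ at the vertices.
Apply Green's formula on $Z_Y$ to $\tilde u$ and $u''=G'\varphi''$, where $\varphi''$ is supported in the interior of $P'$.
The form $\omega(u,u'')$ is closed on each $H_e$. So the boundary integral is the truncation of $\cW(u,u'')$ at height $Y$, up to $O(\ell/Y)$ times products of local norms of $u$ and $u''$ at height $Y$.
These norms are $o(Y^{1/2})$, because the sums $[u]_T$ and $[u'']_T$ converge.
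By Lemma \ref{LemmaLimit}(3) we obtain $\sprod\sigma{G'\varphi''}=\sprod{\tilde u}{\varphi''}$.
Thus the solution $\tilde u-G'\sigma$ vanishes in $P'$, and hence everywhere.

\emph{The flux.}
Let $e_\pm$ be sides in the middle of the two runs of neck sides. Let $q_\pm\in H_{e_\pm}$ be the point at distance $2$ from $e_\pm$ on the perpendicular through its midpoint.
In the new plane, join $q_+$ to $q_-$ by the curve $\mathfrak c$ which follows these perpendiculars and the dual tree of the neck.
It divides the $2$-neighborhood of $P'$ into a left and a right part. Write $\sigma=\sigma_{\rm l}+\sigma_{\rm r}$ accordingly.
For large $\ell$, only neck sides come within distance $1$ of $\mathfrak c$.

To compute $B_I(u,u')$ we may use the following curve in the old plane. It runs from $q_-$ to $q_+$ along the left boundary of the $2$-neighborhood of $P$, cut off at height $Y$, and it joins $q_\pm$ to the endpoints of $I$ through $T(e_\pm)$ and the line $(T_j)$.
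By \eqref{EqRay} and \eqref{EqNeck}, the integrals over the two end pieces tend to zero in probability as $\ell\to\infty$. So does $\int_{\mathfrak c}\omega(\tilde u,\tilde u')$.
As above, the integral over the remaining piece differs by $o(1)$, as $Y\to\infty$, from the integral of $\omega(\tilde u,\tilde u')$ over the left boundary of $Z_Y$.
Green's formula on the left part of $Z_Y$, and the symmetry of $G'$, now give
\[
B_I(u,u')=\sprod{\sigma_{\rm l}}{\tilde u'}-\sprod{\sigma'_{\rm l}}{\tilde u}+o(1)=\sprod{\sigma_{\rm l}}{G'\sigma'_{\rm r}}-\sprod{\sigma'_{\rm l}}{G'\sigma_{\rm r}}+o(1),
\]
where $o(1)$ tends to zero in probability as $\ell\to\infty$. In the same way,
\[
B_I(\bar u,u)/2\iii=\Im\sprod{\bar\sigma_{\rm l}}{G'\sigma_{\rm l}}+\Im\sprod{\bar\sigma_{\rm l}}{G'\sigma_{\rm r}}+o(1).
\]
In each pair $(e,e')$ contributing to a mixed term, either one side is a neck side, or $e$ is left and $e'$ is right.
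By \eqref{EqFar}, \eqref{EqNeck}, \eqref{EqBilinear} and H\"older's inequality, the mixed terms have moments of order $1/6$ bounded by $O(\ell^Ce^{-c\ell})$.
Since $\Im G'\ge0$, the lemma follows on letting $\ell\to\infty$.
\end{proof}

\begin{lemma}\label{LemmaDichotomy}
Almost surely, either $\Im G=0$ or $G=G^+$.
\end{lemma}

\begin{proof}
By countability and continuity, Lemma \ref{LemmaFlux} holds almost surely for all $I$, $\varphi$, $\varphi'$ at once.
The Riemann sums of the positive additive function $I\mapsto B_I(\overline{G\varphi},G\varphi')/2\iii$ define measures $\mu_{\varphi,\varphi'}$. Proposition \ref{PropStationary} applies to them, conditionally on $(\lambda,M)$, with $\rho=\Im G$.
In particular they have no atoms, so they agree with the additive function on arcs. Moreover, $\Im G=\alpha\Phi$ with $\alpha=\alpha_++\alpha_-$.

Suppose that $\alpha>0$, and let $\varphi,\varphi'$ be real. Since $\overline{G\varphi}=G\varphi-2\iii\alpha\Phi\varphi$ and $B_I(G\varphi,G\varphi')=0$, we have
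\[
\alpha B_I(\Phi\varphi,G\varphi')=-\mu_{\varphi,\varphi'}(I).
\]
Similarly, \eqref{EqFreeFlux} gives $B_I(\Phi\varphi,G^\pm\varphi')=-\int_I\overline{\hat\varphi_\pm}\hat\varphi'_\pm\,d\theta$.
Set $G^0=(\alpha_+G^++\alpha_-G^-)/\alpha$. Then $f=(G-G^0)\varphi'$ is a solution on all of $\bH$, and $B_I(\Phi\varphi,f)=0$ for all $\varphi$.
Apply Lemma \ref{LemmaRellich} to the functional $\tau=\int\omega(\cdot,f)$, integrated over the line in the dual tree joining the endpoints of $I$.
The potential $G^+\tau$ vanishes on both sides of the line. Hence the Cauchy data of $f$ vanish, and $f=0$. Thus $G=G^0$.
Now \eqref{EqFreeFlux} yields
\[
0=B_I(G\varphi,G\varphi')=-\frac{4\alpha_+\alpha_-}{\alpha^2}\int_I\Im\bigl(\overline{\hat\varphi_+}\hat\varphi'_+\bigr)\,d\theta .
\]
The integral is not identically zero, so $\alpha_+\alpha_-=0$. Since $\Im G\ge0$, we get $G=G^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremLocal}]
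Fix $p\in\bH$, and set
\[
F_v(\eta)=\min\Bigl(2,\frac{\Im\sprod{\kappa_p}{G_X(\lambda+\iii\eta)\kappa_p}}{\sprod{\kappa_p}{\Phi\kappa_p}}\Bigr),\qquad F(\eta)=\av_vF_v(\eta).
\]
Let $0<\epsilon<1$. On compact subsets of $(0,1]$, the function $F$ converges uniformly in probability to its analog for $\bH$. The latter exceeds $1-\epsilon/2$ on some interval $(0,\eta^*]$.
Let $\mathcal A_n$ be the event that $F(\eta)=1-\epsilon$ for some $\eta\in[\eta_n,\eta^*]$, and let $\eta(X,\lambda)$ be the largest such $\eta$.

Suppose that the probability of $\mathcal A_n$ is bounded below along a subsequence. Then $\eta(X,\lambda)\to0$ in probability on $\mathcal A_n$, and Lemma \ref{LemmaDichotomy} applies. Both of its alternatives are $\Gamma$-invariant.
So at $\eta=\eta(X,\lambda)$, the distance of $F_v$ from $\{0,1\}$ and the differences $F_{v\gamma}-F_v$ tend to zero in probability.
By Lemma \ref{LemmaRandom}(2), so does $F_v-F$. This contradicts $F=1-\epsilon$.

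By continuity, we conclude that $F(\eta_n)>1-\epsilon$ with probability tending to one. Apply Lemma \ref{LemmaDichotomy} once more, with $\eta=\eta_n$ and without conditioning. Since $\epsilon$ is arbitrary, the first alternative has probability zero.
\end{proof}

\section{Eisenstein series}

\begin{proof}[Proof of Proposition \ref{PropSpread}]
We may assume that $\varsigma=\Re s\ge1/2$. Write $z=s(1-s)$. For $p=x+\iii y$ in the upper half-plane set
\[
k(p)=G_\bH(p,\iii;z)-\int_\R\Bigl(\frac y{\abs{p-\xi}^2}\Bigr)^s\beta(\xi)\,d\xi,
\]
where $\beta\in C_c^\infty(\R)$ is normalized so that the leading terms at $\infty$ cancel. Then $(\Delta-z)k=\delta_\iii$.
We have $k\ll y^{1-\varsigma}$ for bounded $p$ away from $\iii$, and $\abs k+\abs{\nabla k}\ll y^\varsigma\abs p^{-2\varsigma-1}$ for large $p$.
Green's formula gives
\begin{equation}\label{EqOneSided}
f(x'+\iii y')=\int_\bH k\Bigl(\frac{p-x'}{y'}\Bigr)(\Delta-z)f(p)\,dp
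\end{equation}
for $f\in C_c^\infty(\bH)$.

The formula also holds when $f$ is the periodic lift of $\psi$ from a cusp, multiplied by a cutoff which rises from $0$ to $1$ on $2y_0\le y\le3y_0$.
Indeed, an integrable solution and its gradient are $O(y^\varsigma)$, so the boundary terms on a Euclidean box of size $R$ are $O(1/R)$.
For $y'\ge y$, the integral of the absolute value of the kernel over $x'\in\R$ is $O(y'^\varsigma y^{1-\varsigma})$.
Integrating against $dy'/y'^2$ and using interior estimates, we get (1), since $1-\varsigma\ge1/3$.

Since $\int\abs{k(x+\iii y)}\,dx\,dy/y<\infty$, formula \eqref{EqOneSided} also gives
\begin{equation}\label{EqLone}
\norm f_1\ll\norm{(\Delta-z)f}_1,\qquad f\in C_c^\infty(\bH).
\end{equation}
The same inequality, with the same constant, holds on the quotient of $\bH$ by a finite or virtually infinite cyclic discrete group. In the latter case lift $f$, cut it off to $N$ periods, and let $N\to\infty$.

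Let $Y$ be large and $\epsilon$ small. For a cell $T$ let $w(T)$ be the maximum of $\abs\psi+\abs{\nabla\psi}$ on $T\cap\{y\le2Y\}$. Then $\sum w(T)\ll_Y\norm\psi_1$.
Let $S$ consist of the $\lfloor\delta(\epsilon)n\rfloor$ cells of largest weight. Give an edge between $T,T'\in S$ the weight $w(T)+w(T')$, and delete edges as in Lemma \ref{LemmaRandom}(3).
Let $\chi$ be the product of two cutoffs. The first falls from $1$ to $0$ on $Y\le y\le2Y$. The second equals $1$ on the cells of $S$, except in thin collars of the deleted sides, near which it vanishes. It falls to $0$ in thin collars inside the cells adjacent to $S$.
Inequality \eqref{EqLone} applies to each component of the support of $\chi\psi$.
Estimating $[\Delta,\chi]\psi$ and $(1-\chi)\psi$ with the help of (1), we obtain
\[
\norm\psi_1\le CY^{-1/3}\norm\psi_1+C_Y\Bigl(\epsilon\norm\psi_1+\sum_{T\notin S}w(T)\Bigr).
\]
Choose first $Y$ and then $\epsilon$ so that the terms containing $\norm\psi_1$ can be absorbed on the left. Then some cell outside $S$, and hence every cell of $S$, has weight $\gg\norm\psi_1/n$. This proves (2).
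\end{proof}

\begin{proof}[Proof of Proposition \ref{PropFamily}]
Let $\mathfrak D$ be a closed disc in the upper half of the $s$-plane, centered on the line $\Re s=1/2$ and of radius at most $1/10$, whose interior contains the segment corresponding to $J$. Fix an interior point $s_0$ with $\Re s_0>1/2$.
Regard $E(s)=(E_1(s),\dots,E_m(s))$ as a row of vectors in $L^2(X^0)$.
By the functional equation $E(s)=E(1-s)C_X(s)$, the span of $E(s)$ for $\Re s\ge1/2$ and the span of $E(1-s)$ for $\Re s\le1/2$ form a holomorphic vector bundle of rank $m$ near $\mathfrak D$. Let
\[
F(s)=E(s)A_+(s)=E(1-s)A_-(s)
\]
be a global holomorphic frame, the two expressions being used on the respective sides of the line.

For $\Re s>1/2$ and $s$ in $\mathfrak D$ or its complex conjugate, the singular values of $E(s)$ lie between $c$ and $C/(\Re s-1/2)$.
The lower bound comes from the constant terms on $\{1<\iota\le4\}$, since $y^s$ and $y^{1-s}$ are uniformly independent.
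The upper bound comes from the formula $E_i=h_i-G_X(z)(\Delta-z)h_i$, where $h_i$ is $\iota^s$ times a cutoff in the $i$-th cusp.
The function which equals $\log\abs{\det A_\pm}$ on the two sides of the line is continuous, because $\abs{c_X}=1$ there. Its Laplacian is, up to sign, the measure $(c_X'/c_X)\,dt$ on the line, which has total variation $O(n)$ by \eqref{EqMS}.
By the Poisson--Jensen formula, $\log\det F^*F$ at $s_0$ differs by $O(n)$ from the Poisson integral of its values on $\partial\mathfrak D$.

By the Wiener--Masani factorization theorem \cite{WM}, a positive definite real analytic matrix function on a circle is of the form $Q^*Q$, with $Q$ holomorphic and invertible on the closed disc.
Apply this to $F^*F$ and replace $F$ by $FQ^{-1}$. Then $F$ is orthonormal on $\partial\mathfrak D$, and $\det F^*F(s_0)\ge e^{-Cn}$.
All singular values of $F(s_0)$ are at most one, so the two largest are at least $e^{-C'n/m}$.
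We can therefore choose a unit vector $b$ such that $\psi_0(s)=F(s)b$ has norm at most one on $\mathfrak D$, while $\psi_0(s_0)$ has norm at least $e^{-C'n/m}$ and is orthogonal in $L^2(X^0)$ to the Eisenstein series of $\Gamma$.

Set $\psi=\psi_0-\Av\psi_0$. The function $\Av\psi_0(s_0)$ is a multiple of the Eisenstein series of $\Gamma$, so the lower bound persists for $\psi(s_0)$.
By Proposition \ref{PropSpread}(1) and interior estimates, the norms of an integrable solution in $L^1(X)$ and $L^2(X^0)$ agree up to factors $O(n^C)$.
Thus, in the variable $z=s(1-s)$, the subharmonic function $U(z)=\log\norm{\psi(z)}_1$ exceeds its value at a fixed interior point by at most $O(D)$, where $D=n/m+\log n$.
On a neighborhood of $J$ we may therefore write
\[
U(z)=\int\log\abs{z-\zeta}\,d\nu(\zeta)+h(z),
\]
where $\nu\ge0$ has mass $O(D)$ and $h$ is harmonic with gradient $O(D)$.

Let $\zeta^*=\zeta\pm\iii r$, with the sign which moves $\zeta$ away from $\R$. For $\abs{z-\lambda}\le r$ we have
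\[
\log\frac{\abs{z-\zeta}}{\abs{\lambda-\zeta}}\le\Re\frac{z-\lambda}{\lambda-\zeta^*}+C\log\Bigl(2+\frac r{\abs{\lambda-\zeta}}\Bigr)\min\Bigl(1,\frac{r^2}{\abs{\lambda-\zeta}^2}\Bigr).
\]
The integral of the last term over $\lambda\in\R$ is $O(r)$.
The function $\int d\nu(\zeta)/(\lambda-\zeta^*)$ is a sum of boundary values of two Cauchy transforms of measures on $\R$, of total mass $O(D)$. So its weak $L^1$-norm is $O(D)$.
Hence $\sup_{\abs{z-\lambda}\le r}U(z)\le U(\lambda)+1$ outside a set of measure $O(rD)$.
\end{proof}

\section{Winding numbers and limit multiplicities}

\begin{corollary}\label{CorLM}
Let $J\subset(1/4,\infty)$ be a compact interval, and let $I$ be the corresponding interval of values $t>0$. For a uniformly random subgroup, or torsion-free subgroup, of index $n$ in $\PSL_2(\Z)$, we have
\[
\frac{N_X(J)}{\vol(X)}\longrightarrow0,\qquad
-\frac1{2\pi\vol(X)}\int_I\frac{c_X'}{c_X}(\tfrac12+\iii t)\,dt\longrightarrow\mu_{\pl}(J)
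\]
in probability. In particular, there is a collection containing almost all subgroups in which no sequence with $n\to\infty$ has the spherical limit multiplicity property.
\end{corollary}

\begin{proof}
The first limit is Theorem \ref{TheoremMain}. Let $e_J$ be the kernel of the spectral projection of $\Delta$ onto $J$. Then
\[
\int_{X^0}e_J(p,p)\,dp=\sum_{\lambda_j\in J}\norm{u_j}_{L^2(X^0)}^2+\frac1{2\pi}\int_I\sum_i\norm{E_i(\tfrac12+\iii t)}_{L^2(X^0)}^2\,dt .
\]
By \eqref{EqBessel} and the convergence of spectral measures, the left-hand side is $\vol(X)\mu_{\pl}(J)+o(n)$. The first term on the right is $o(n)$.
The complement of $X^0$ has area $O(m)$. So by \eqref{EqBessel} and \eqref{EqMS}, the second term is $-\frac1{2\pi}\int_Ic_X'/c_X\,dt+O(m)$. Finally, $m=o(n)$.
\end{proof}

\begin{remark}
In the torsion-free case almost all $X$ have $m\sim\log n$ \cite{PiS}. The winding number per Eisenstein series is then of order $n/\log n$.
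Property (TWN) asserts a bound of the form $O(\operatorname{level}^\epsilon)$ for the normalizing factor of each Eisenstein series of a congruence subgroup. The corresponding bound in terms of the index is thus false for almost all torsion-free subgroups.
\end{remark}

\begin{remark}
The proof uses only the invariance of the measure under flips and changes of frame, together with Lemma \ref{LemmaRandom}. It gives no rate of convergence.
One may expect that for almost all $X$ every cusp form with eigenvalue at most $\Lambda$ comes from the modular surface, but we do not prove this.
Also, $\Lambda$ is fixed throughout, so that we obtain no information on Weyl's law for an individual subgroup.
\end{remark}

\begin{thebibliography}{GLMS}

\bibitem[ABB]{ABB} M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault and I.~Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. \textbf{185} (2017).

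\bibitem[ASW]{ASW} M.~Aizenman, R.~Sims and S.~Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields \textbf{136} (2006).

\bibitem[BS]{BS} \'A.~Backhausz and B.~Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. \textbf{47} (2019).

\bibitem[BHY]{BHY} R.~Bauerschmidt, J.~Huang and H.-T.~Yau, \emph{Local Kesten--McKay law for random regular graphs}, Comm. Math. Phys. \textbf{369} (2019).

\bibitem[Bol]{Bol} B.~Bollob\'as, \emph{A probabilistic proof of an asymptotic formula for the number of labelled regular graphs}, European J. Combin. \textbf{1} (1980).

\bibitem[Bor]{Bor} C.~Bordenave, \emph{A new proof of Friedman's second eigenvalue theorem and its extension to random lifts}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[BM]{BM} R.~Brooks and E.~Makover, \emph{Random construction of Riemann surfaces}, J. Differential Geom. \textbf{68} (2004).

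\bibitem[CS]{CS} M.~Cowling and T.~Steger, \emph{The irreducibility of restrictions of unitary representations to lattices}, J. Reine Angew. Math. \textbf{420} (1991).

\bibitem[DW]{DW} D.~DeGeorge and N.~Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\bs G)$}, Ann. of Math. \textbf{107} (1978).

\bibitem[FL18]{FL18} T.~Finis and E.~Lapid, \emph{An approximation principle for congruence subgroups II: application to the limit multiplicity problem}, arXiv:1504.04795.

\bibitem[FL19]{FL19} T.~Finis and E.~Lapid, \emph{On the analytic properties of intertwining operators II: local degree bounds and limit multiplicities}, Israel J. Math. \textbf{230} (2019).

\bibitem[FLM]{FLM} T.~Finis, E.~Lapid and W.~M\"uller, \emph{Limit multiplicities for principal congruence subgroups of $\operatorname{GL}(n)$ and $\operatorname{SL}(n)$}, J. Inst. Math. Jussieu \textbf{14} (2015).

\bibitem[Fo]{Fo} G.~D.~Forney, \emph{Minimal bases of rational vector spaces, with applications to multivariable linear systems}, SIAM J. Control \textbf{13} (1975).

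\bibitem[GLMS]{GLMS} I.~Glazer, E.~Lapid, Z.~Mao and M.~Shusterman, \emph{Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups}, arXiv:2611.27688.

\bibitem[GMM]{GMM} V.~Guruswami, P.~Manohar and J.~Mosheiff, \emph{$\ell_p$-spread and restricted isometry properties of random sparse biregular matrices}, Computational Complexity Conference (2022).

\bibitem[HHW]{HHW} Y.~He, J.~Huang and X.~Wang, \emph{Bulk universality of random regular graphs}, arXiv:2610.08127.

\bibitem[HJ]{HJ} L.~Hillairet and C.~Judge, \emph{Hyperbolic triangles without embedded eigenvalues}, Ann. of Math. \textbf{187} (2018).

\bibitem[HLW]{HLW} S.~Hoory, N.~Linial and A.~Wigderson, \emph{Expander graphs and their applications}, Bull. Amer. Math. Soc. \textbf{43} (2006).

\bibitem[HY]{HY} J.~Huang and H.-T.~Yau, \emph{Spectrum of random $d$-regular graphs up to the edge}, Comm. Pure Appl. Math. \textbf{77} (2024).

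\bibitem[Iw]{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[KT]{KT} E.~Kim and Z.~Tao, \emph{Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces}, arXiv:2603.01127.

\bibitem[Lu]{Lu} W.~Luo, \emph{Nonvanishing of $L$-values and the Weyl law}, Ann. of Math. \textbf{154} (2001).

\bibitem[MW]{MW} L.~Moser and M.~Wyman, \emph{On solutions of $x^d=1$ in symmetric groups}, Canad. J. Math. \textbf{7} (1955).

\bibitem[Ne]{Ne} M.~Newman, \emph{Asymptotic formulas related to free products of cyclic groups}, Math. Comp. \textbf{30} (1976).

\bibitem[Pe]{Pe} R.~C.~Penner, \emph{Universal constructions in Teichm\"uller theory}, Adv. Math. \textbf{98} (1993).

\bibitem[PS85]{PS85} R.~Phillips and P.~Sarnak, \emph{On cusp forms for co-finite subgroups of $\PSL(2,\R)$}, Invent. Math. \textbf{80} (1985).

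\bibitem[PS91]{PS91} R.~Phillips and P.~Sarnak, \emph{The spectrum of Fermat curves}, Geom. Funct. Anal. \textbf{1} (1991).

\bibitem[PiS]{PiS} N.~Pippenger and K.~Schleich, \emph{Topological characteristics of random surfaces generated by cubic interactions}, arXiv:gr-qc/0306049.

\bibitem[WM]{WM} N.~Wiener and P.~Masani, \emph{The prediction theory of multivariate stochastic processes I}, Acta Math. \textbf{98} (1957).

\bibitem[Wo]{Wo} S.~Wolpert, \emph{Disappearance of cusp forms in special families}, Ann. of Math. \textbf{139} (1994).

\end{thebibliography}

\end{document}
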